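\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb{E}}

\title{On conditional information inequalities\\ that force long secret shares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the 1990s, conditional information inequalities yielded two lower bounds for secret sharing among $n$ participants. For some access structures the shares must be $\Omega(n/\log n)$ times longer than the secret. For some structures defined by graphs they must be $\Omega(\log n)$ times longer. To our knowledge, the order of growth has not been improved in either case.

We improve both bounds, the second one exponentially. We construct bipartite graphs on $n$ vertices such that, in every scheme, the average share is at least $n^{1/10}$ times longer than the secret. For general access structures we prove the bound $\Omega(n)$, which is the best that Shannon-type inequalities can give. Our inequalities are not essentially conditional, so the bounds extend to imperfect schemes and to Kolmogorov complexity.
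\end{abstract}

\section{Introduction}

An \emph{access structure} $\Gamma$ on a set of $n$ participants is a family of subsets that is closed under taking supersets. Its members are called \emph{qualified}. A \emph{perfect secret sharing scheme} for $\Gamma$ consists of jointly distributed random variables with finite ranges: a secret $S$ with $H(S)>0$, and a share $X_v$ for each participant $v$. Writing $X_T=(X_v)_{v\in T}$, we require
\begin{equation}\label{perfect}
H(S|X_T)=0\ \text{ for } T\in\Gamma,\qquad I(S:X_T)=0\ \text{ for } T\notin\Gamma .
\end{equation}
The \emph{average information ratio} of $\Gamma$ is
$$
\sigma(\Gamma)=\inf\ \frac{\sum_v H(X_v)}{n\,H(S)},
$$
where the infimum is over all perfect schemes, linear or not, with secrets of any length. A lower bound on $\sigma(\Gamma)$ is also a lower bound for the longest share.

The requirements~(\ref{perfect}) are linear equations for entropies. Hence a claim $\sigma(\Gamma)\ge\lambda$ is a \emph{conditional information inequality} in the sense of Zhang and Yeung~\cite{zy97} and of Kaced and Romashchenko~\cite{kr11}; see also~\cite{akns}. How large $\sigma(\Gamma)$ can be is a central question of secret sharing~\cite{survey}, and one of the main reasons for studying information inequalities.

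In 1994 L.~Csirmaz found access structures with ratio
\begin{equation}\label{old-general}
\Omega(n/\log n),
\end{equation}
see~\cite{cs97} for the longest share and~\cite{cs96} for the average. He also showed that Shannon-type inequalities cannot prove any bound above $n$. Non Shannon-type inequalities were discovered soon afterwards~\cite{zy98}, but they have not led to a better asymptotic bound (cf.~\cite{bo}).

The most studied special case is that of \emph{graphs}. Here the participants are the vertices, and a set is qualified if it contains an edge. Every graph has ratio $O(n/\log n)$ by the theorem of Erd\H{o}s and Pyber~\cite{ep}. The best lower bound known to us is
\begin{equation}\label{old-graph}
\Omega(\log n),
\end{equation}
see~\cite{vandijk,bddv,cube}. A bound $\Omega(\sqrt n)$ is known for linear schemes~\cite{bgp}, but nonlinear schemes can be much shorter than linear ones. They achieve shares of size $n^{o(1)}$ for almost all graphs~\cite{bf}, and for all graphs if only pairs of participants must be kept ignorant~\cite{lvw}. So it was conceivable that every graph has ratio $n^{o(1)}$.

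We prove that this is false: the bound~(\ref{old-graph}) can be raised to $n^{1/10}$. For our graphs we determine the ratio up to a factor of $4$. We also raise~(\ref{old-general}) to $\Omega(n)$, which closes the gap between Csirmaz's bound and his barrier. For $k$-uniform hypergraphs with fixed $k$, Beimel~\cite{hyper} proved the bound $\Omega(n^{1-1/(k-1)})$. We replace $k-1$ in this exponent by the $k$th Fibonacci number, which is an improvement for $k\ge5$.

Two questions remain open. We do not know the right exponent for graphs. Nor do we prove a superlinear bound for general access structures, which would require more than Shannon-type inequalities.

Section~\ref{sec-graphs} treats graphs, and Section~\ref{sec-general} treats general access structures and hypergraphs. In Section~\ref{sec-uncond} we remove the constraints~(\ref{perfect}) and pass to Kolmogorov complexity.

\section{Graphs that cannot be realized with short shares}\label{sec-graphs}

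The standard example for~(\ref{old-graph}) is the $d$-dimensional cube, whose ratio is $d/2$~\cite{cube}. The inductive step of that proof rests on a conditional inequality, which we use in the following form.

\begin{lemma}\label{lemma-step}
Let $A,B,C,D,S$ be random variables with
$$I(S:B,C)=H(S|A,B)=0.$$
Then $H(S)\le I(A:D|C)+I(B,S:A|C,D)$.
\end{lemma}
\begin{proof}
By the chain rule the right-hand side equals $I(A:B,S,D|C)$. For arbitrary random variables we have
\begin{equation}\label{step-uncond}
I(A:B,S,D|C)\ \ge\ I(A:S|B,C)\ \ge\ H(S)-I(S:B,C)-H(S|A,B).
\end{equation}
The last two terms vanish by assumption.
\end{proof}

In the cube, every further use of this inequality doubles the number of vertices. We shall use it $t$ times in a graph whose size is polynomial in $t$.

Let $M$ be a finite set of positions, and let $J_1,\ldots,J_t$ be subsets of $M$. A \emph{word} is an element of $\{0,1\}^M$. The bipartite graph $G(J_1,\ldots,J_t)$ has one left vertex and one right vertex for each word. The left vertex $x$ is adjacent to the right vertex $y$ if $x$ and $y$ agree on at least one of the sets $J_m$. We measure the overlaps of the sets by
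$$
\beta=\sum_{m=1}^{t}\ \sum_{1\le a<b\le t}2^{-|J_m\setminus(J_a\cap J_b)|}.
$$

\begin{theorem}\label{th-graph}
(a) If $\beta\le 1/2$, then the graph $G=G(J_1,\ldots,J_t)$ satisfies
$$t/4\ \le\ \sigma(G)\ \le\ t.$$

(b) For every $n$ there is a bipartite graph $G$ on $n$ vertices such that, as $n\to\infty$,
$$
\sigma(G)=\Omega(n^{\gamma}),\qquad \gamma=\tfrac14\log_2\tfrac43=0.1037\ldots
$$
In particular, $\sigma(G)\ge n^{1/10}$ for all large $n$.
\end{theorem}

\begin{proof}
(a) For the upper bound, let $S$ be a uniform bit. For each $m$ and each string $w\in\{0,1\}^{J_m}$ choose an independent uniform bit $k_{m,w}$. For every $m$, the left vertex $x$ receives $k_{m,x|J_m}$ and the right vertex $y$ receives $S\oplus k_{m,y|J_m}$. The ends of an edge recover $S$. An independent set never holds both $k_{m,w}$ and $S\oplus k_{m,w}$, so it learns nothing. Every share has $t$ bits.

For the lower bound, fix any perfect scheme. Let $A_x$ be the share of the left vertex $x$ and $B_y$ the share of the right vertex $y$. For a set $Z$ of words put $A_Z=(A_x)_{x\in Z}$.

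The idea is to reveal left shares in $t$ rounds. In round $j$, each right vertex is shown the share of one new neighbor. This share may be informative for it. If not, the share was predictable from the neighbors shown earlier. The overlaps of the sets $J_m$ then give one small collection of shares that makes such predictions for \emph{all} left vertices at once. So in each round the uncertainty drops on one side or the other. Fixing the bits outside $J_j$ and tabulating the earlier values is the device of Nisan and Wigderson~\cite{nw}; see also~\cite{trevisan}.

\medskip\noindent
\emph{The revealed sets.} Choose independent uniform words $z_1,\ldots,z_t$, independent of the scheme. Let $\pi_j(x)$ be the word that equals $x$ on $J_j$ and equals $z_j$ outside $J_j$. For $0\le j\le t$ define
$$
P_j(y)=\{\pi_a(y): 1\le a\le j\},\qquad
W_j=\{\pi_a(\pi_b(x)): 1\le a<b\le j,\ x\in\{0,1\}^M\}.
$$
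We regard these as sets of left vertices. They depend only on $z_1,\ldots,z_j$ (and on $y$), they grow with $j$, and $P_0(y)=W_0=\emptyset$. By definition,
\begin{equation}\label{inclusion}
P_{j-1}(\pi_j(x))\subseteq W_j\qquad\text{for every word }x .
\end{equation}

We claim that, for any fixed $z_1,\ldots,z_j$, a uniformly chosen right vertex $y$ has a neighbor in $W_j$ with probability at most $\beta$. Indeed, fix $a<b\le j$. Every word $\pi_a(\pi_b(x))$ equals $z_a$ outside $J_a$ and equals $z_b$ on $J_a\setminus J_b$. So all these words coincide outside $J_a\cap J_b$. If $y$ agrees with one of them on $J_m$, then $y$ has prescribed values on $J_m\setminus(J_a\cap J_b)$. This happens with probability $2^{-|J_m\setminus(J_a\cap J_b)|}$. Summing over $m,a,b$ proves the claim.

\medskip\noindent
\emph{The drop of entropy in one round.} In what follows, entropies are computed for fixed values of the words, and $\E$ denotes the average over the words. With $x$ and $y$ uniform and independent of $z_1,\ldots,z_t$, put
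$$
\Phi_j=\E\,H(A_x\,|\,A_{W_j}),\qquad
\Psi_j=\E\,H(B_y,S\,|\,A_{W_j},A_{P_j(y)}).
$$

Fix $j\ge1$. Let $\E_j$ denote the average over the following experiment: choose $z_1,\ldots,z_{j-1}$, and independently choose a pair $(x,y)$ uniformly among the pairs of words that agree on $J_j$. The key observation is that this pair can be generated from either end. We may take a uniform $x$ and set $y=\pi_j(x)$, or take a uniform $y$ and set $x=\pi_j(y)$. Both ways give the stated distribution, because $z_j$ is uniform and independent of $z_1,\ldots,z_{j-1}$.

Write $C=A_{W_{j-1}}$ and $D=A_{P_{j-1}(y)}$. Generate the pair in the first way. By~(\ref{inclusion}), the tuple $A_{W_j}$ contains both $C$ and $D$. Hence
$$
\Phi_{j-1}-\Phi_j\ \ge\ \E_j\, I(A_x:D\,|\,C).
$$
Now generate the pair in the second way. Then $P_j(y)=P_{j-1}(y)\cup\{x\}$, and $W_j\supseteq W_{j-1}$. Hence
$$
\Psi_{j-1}-\Psi_j\ \ge\ \E_j\, I(B_y,S:A_x\,|\,C,D).
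$$
Both averages refer to the same experiment, so we can add them:
\begin{equation}\label{drop}
(\Phi_{j-1}+\Psi_{j-1})-(\Phi_j+\Psi_j)\ \ge\
\E_j\big[\,I(A_x:D|C)+I(B_y,S:A_x|C,D)\,\big].
\end{equation}

The expression in brackets is never negative. The vertices $x$ and $y$ are always adjacent, so $H(S|A_x,B_y)=0$. In this experiment $y$ is uniform and independent of $W_{j-1}$. By the claim, with probability at least $1-\beta\ge1/2$ it has no neighbor in $W_{j-1}$. In that case $y$ and the left vertices in $W_{j-1}$ form an independent set, so $I(S:B_y,C)=0$. Lemma~\ref{lemma-step} then shows that the bracket is at least $H(S)$. Thus the right-hand side of~(\ref{drop}) is at least $H(S)/2$.

\medskip\noindent
\emph{The total drop.} Sum~(\ref{drop}) over $j=1,\ldots,t$. With $Z=W_t\cup P_t(y)$ we get
\begin{equation}\label{total}
\begin{split}
\frac t2\,H(S)\ &\le\ \E\,I(A_x:A_{W_t})+\E\,I(B_y,S:A_Z)\\
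&\le\ \E\,H(A_x)+\E\,H(B_y)+\E\,I(S:A_Z).
\end{split}
\end{equation}
The last term is zero, since $Z$ contains only left vertices. The sum of the other two terms is twice the average entropy of a share. Therefore $\sigma(G)\ge t/4$.

\medskip
(b) Let $M$ consist of $r$ disjoint pairs of positions, and let
$$t=\big\lfloor \tfrac12(4/3)^{r/2}\big\rfloor .$$
Each set $J_m$ takes one position from every pair, and all these choices are uniform and independent. We compute the expectation of a term of $\beta$.

If $m\in\{a,b\}$, the position that $J_m$ takes from a given pair lies in $J_a\cap J_b$ with probability $1/2$. So the term has expectation $(\frac12+\frac12\cdot\frac12)^r=(3/4)^r$. There are at most $t^2$ such terms.

If $m\notin\{a,b\}$, this probability is $1/4$, and the expectation is $(\frac14+\frac34\cdot\frac12)^r=(5/8)^r$. There are at most $t^3/2$ such terms. Hence
$$
\E\,\beta\ \le\ t^2\Big(\frac34\Big)^r+\frac{t^3}{2}\Big(\frac58\Big)^r
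\ \le\ \frac14+\frac1{16}\Big(\frac{25}{27}\Big)^{r/2}\ <\ \frac12 .
$$
So some choice of the sets has $\beta\le1/2$. Its graph has $n=2\cdot4^r$ vertices, and by (a) its ratio is at least $t/4=\Theta(n^\gamma)$. For other values of $n$, take the largest $r$ that fits and add isolated vertices. This loses only a constant factor.
\end{proof}

The graphs in (b) can be constructed deterministically in time polynomial in $n$. It suffices to make the $rt$ choices one at a time, never increasing the conditional expectation of $\beta$.

\section{Conditional inequalities at the limit of the Shannon-type method}\label{sec-general}

For general access structures, the following limit is known.

\begin{theorem}[Csirmaz, \cite{cs97}]
For every access structure on $n$ participants there is a polymatroid that satisfies~(\ref{perfect}), gives the secret rank $1$, and gives each share rank at most $n$.
\end{theorem}

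We show that this limit is attained up to a constant factor. Let $F_1=F_2=1$, $F_3=2,\ldots$ be the Fibonacci numbers. A $k$-uniform hypergraph defines an access structure in which a set is qualified if it contains a hyperedge.

\begin{theorem}\label{th-general}
(a) For every $n\ge8$ there is an explicit access structure $\Gamma$ on $n$ participants with $\sigma(\Gamma)\ge n/128$.

(b) For every fixed $k\ge3$ there are explicit $k$-uniform hypergraphs on $n$ vertices with ratio $\Omega(n^{1-1/F_k})$.
\end{theorem}

\begin{proof}
We start from a standard inequality, valid for all random variables:
\begin{equation}\label{square}
I(A:B|C)\ \ge\ H(S|C)-H(S|A,C)-H(S|B,C).
\end{equation}
In a perfect scheme it gives $I(X_u:X_v|X_T)\ge H(S)$ whenever $T$ is unqualified while $T\cup\{u\}$ and $T\cup\{v\}$ are qualified.

Our aim is to split the mutual information between two groups of participants into quadratically many such terms. The proofs in~\cite{cs97,hyper} split one group by the chain rule, and use members of the other group to label the terms. We repeat this step, exchanging the roles of the two groups each time.

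\medskip\noindent
\emph{Systems.} A \emph{system} with parameters $(a,b,N,h)$ consists of disjoint sets $U,V$ with $|U|=a$, $|V|=b$, and $N$ quadruples $(u_\ell,v_\ell,K_\ell,T_\ell)$. Here
$$
K_\ell\subseteq T_\ell\subseteq U\cup V,\qquad |K_\ell|=h,\qquad
u_\ell\in U\setminus T_\ell,\qquad v_\ell\in V\setminus T_\ell .
$$
We require two properties:
\begin{itemize}
\item[(i)] $K_\ell\subseteq T_{\ell'}$ only if $\ell=\ell'$;
\item[(ii)] for all random variables $(X_w)_{w\in U\cup V}$ and $Y$,
$$
I(X_U:X_V|Y)\ \ge\ \sum_{\ell=1}^N I(X_{u_\ell}:X_{v_\ell}\,|\,X_{T_\ell},Y).
$$
\end{itemize}

Given a system, call a set qualified if it contains $K_\ell\cup\{u_\ell\}$ or $K_\ell\cup\{v_\ell\}$ for some $\ell$. The set $T_\ell$ contains neither $u_\ell$ nor $v_\ell$, and by (i) it contains no $K_{\ell'}$ with $\ell'\ne\ell$. So $T_\ell$ is unqualified, while $T_\ell\cup\{u_\ell\}$ and $T_\ell\cup\{v_\ell\}$ are qualified. By (ii) and~(\ref{square}), every perfect scheme has $I(X_U:X_V)\ge N\,H(S)$. Consequently
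\begin{equation}\label{both-sides}
\sum_{w\in U}H(X_w)\ge N\,H(S)\qquad\text{and}\qquad\sum_{w\in V}H(X_w)\ge N\,H(S).
\end{equation}

\medskip\noindent
\emph{Enlarging a system.} There is a trivial system with parameters $(1,1,1,0)$, in which $K_1=T_1=\emptyset$. For any integer $f\ge1$, we now transform parameters as follows:
\begin{equation}\label{recursion}
(a,b,N,h)\ \longmapsto\ (fb,\ a+f,\ fN,\ h+1).
\end{equation}
Take disjoint copies $V_1,\ldots,V_f$ of $V$ and new elements $e_1,\ldots,e_f$. The new groups are
$$
U'=V_1\cup\dots\cup V_f,\qquad V'=U\cup\{e_1,\ldots,e_f\}.
$$
Write $V_{<i}=V_1\cup\dots\cup V_{i-1}$. A superscript $i$ means that elements of $V$ are replaced by their copies in $V_i$, while elements of $U$ are unchanged. For each pair $(i,\ell)$ take the quadruple
$$
\big(\,v_\ell^i,\ \ u_\ell,\ \ K_\ell^i\cup\{e_i\},\ \ T_\ell^i\cup\{e_i\}\cup V_{<i}\,\big).
$$

To check (i), suppose that the third entry for $(i,\ell)$ is contained in the fourth entry for $(i',\ell')$. The element $e_i$ forces $i=i'$. Since $K_\ell^i$ is disjoint from $V_{<i}$, we get $K_\ell\subseteq T_{\ell'}$, and so $\ell=\ell'$.

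To check (ii), use the chain rule twice:
$$
I(X_{U'}:X_{V'}|Y)=\sum_{i=1}^f I(X_{V_i}:X_{V'}\,|\,X_{V_{<i}},Y)
\ge\sum_{i=1}^f I(X_{V_i}:X_U\,|\,X_{e_i},X_{V_{<i}},Y).
$$
Then apply (ii) for the old system to each summand, with $(X_{e_i},X_{V_{<i}},Y)$ in place of $Y$.

\medskip
(a) Two applications of~(\ref{recursion}) with $f=2$ turn $(a,b,N)$ into $(2a+4,\,2b+2,\,4N)$. Starting from the trivial system, after $2s$ applications we have
$$
a=5\cdot2^s-4,\qquad b=3\cdot2^s-2,\qquad N=4^s .
$$
Choose $s$ with $2^{s+3}\le n<2^{s+4}$. Then $a+b\le n$, and we add $n-a-b$ participants who play no role. By~(\ref{both-sides}), the total entropy of the shares is at least $2\cdot4^sH(S)\ge n^2H(S)/128$.

\medskip
(b) Apply~(\ref{recursion}) to the trivial system with $f=m$, where $m$ is large. This gives parameters $(m,m+1,m,1)$. Then apply it $k-2$ more times, each time with $f$ equal to the current value of $a$. Such a step turns $(a,b,N)$ into $(ab,2a,aN)$. By induction on $k$, the result has
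$$
a=\Theta(m^{F_k}),\qquad b=\Theta(m^{F_{k-1}}),\qquad N=\Theta(ab/m),\qquad h=k-1,
$$
with constants that depend only on $k$. The sets $K_\ell\cup\{u_\ell\}$ and $K_\ell\cup\{v_\ell\}$ form a $k$-uniform hypergraph. Every hyperedge meets $V$, since it contains one of the elements $e_i$ added in the last step.

Take $\lceil a/b\rceil$ copies of this hypergraph that share $U$ and have disjoint copies of $V$. The hypergraph induced on $U$ and any one copy of $V$ is the original one. So~(\ref{both-sides}) applies to every copy of $V$. We get $n=\Theta(a)$ vertices, and the total entropy of the shares is at least
$$
\frac ab\,N\,H(S)=\Theta\big(n^{2-1/F_k}\big)\,H(S).
$$
Other values of $n$ are handled by adding isolated vertices.
\end{proof}

\section{Unconditional form and Kolmogorov complexity}\label{sec-uncond}

Kaced and Romashchenko~\cite{kr11} showed that some conditional inequalities are \emph{essentially conditional}. They cannot be made unconditional by adding multiples of the constraints, and some of them even fail for almost entropic points~\cite{kr13}. The inequalities of this paper are not of that kind.

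For an access structure $\Gamma$ and arbitrary random variables $S$, $(X_v)$, define the \emph{defect}
$$
\delta=\max\Big\{\max_{T\in\Gamma}H(S|X_T),\ \max_{T\notin\Gamma}I(S:X_T)\Big\}.
$$

\begin{proposition}\label{prop}
Let $\Gamma$ be one of the access structures from Theorem~\ref{th-graph} (with $t\ge2$) or Theorem~\ref{th-general}. Let $\lambda$ be the lower bound on $\sigma(\Gamma)$ proven there. Then all random variables satisfy
\begin{equation}\label{robust}
\frac1n\sum_v H(X_v)\ \ge\ \lambda\,\big(H(S)-3\delta\big).
\end{equation}
\end{proposition}
\begin{proof}
We may assume $H(S)\ge3\delta$. In the proof of Theorem~\ref{th-general}, inequality~(\ref{square}) bounds each of the $N$ terms from below by $H(S)-3\delta$. The rest of that proof is unchanged.

In the proof of Theorem~\ref{th-graph}, use~(\ref{step-uncond}) in place of Lemma~\ref{lemma-step}. Each round then contributes at least $(H(S)-2\delta)/2$, and the last term of~(\ref{total}) is at most $\delta$. Since $t\ge2$,
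$$
\E\,H(A_x)+\E\,H(B_y)\ \ge\ \frac t2\big(H(S)-2\delta\big)-\delta\ \ge\ \frac t2\big(H(S)-3\delta\big).
$$
This is~(\ref{robust}) with $\lambda=t/4$.
\end{proof}

Replacing the maximum in $\delta$ by a sum turns~(\ref{robust}) into an unconditional linear information inequality. By continuity, (\ref{robust}) also holds for almost entropic points. Moreover, our bounds lose only a constant factor for imperfect schemes with, say, $\delta\le H(S)/4$.

Secret sharing can also be defined for individual strings, with Kolmogorov complexity $K$ in place of entropy~\cite{kaced}. Let $s$ and $(x_v)$ be strings of total length $L$. Suppose that $K(s|x_T)\le\delta$ for all qualified $T$, and $I(s:x_T)\le\delta$ for all unqualified $T$. The proof of Proposition~\ref{prop} uses only basic inequalities, and their number depends only on $\Gamma$. Each of them holds for Kolmogorov complexity up to $O(\log L)$, see~\cite{hrsv}. Therefore
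$$
\frac1n\sum_v K(x_v)\ \ge\ \lambda\,\big(K(s)-3\delta\big)-O(\log L),
$$
where the constant in $O(\log L)$ depends on $\Gamma$ but not on the strings.

\end{document}
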